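\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\GG{\mathbb G}
\def\BB{\mathbb B}
\def\HH{\mathbb H}
\def\g{\mathfrak g}
\def\cL{\mathcal L}
\def\eps{\varepsilon}
\def\Ad{\operatorname{Ad}}
\def\diam{\operatorname{diam}}

\begin{document}

\title[H\"older charts of stratified Lie groups]{H\"older charts of stratified Lie groups: Gromov's exponent, curvature pinching and Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical Schatten index of commutators on a stratified Lie group is the homogeneous dimension, not the topological one. How far a change of coordinates can reconcile the two geometries is Gromov's H\"older equivalence problem. We solve it for the first Heisenberg group: a locally $\alpha$-H\"older homeomorphism $\RR^3\to\HH^1$ exists if and only if $\alpha<2/3$. This disproves the conjecture that $1/2$ is optimal. On every stratified group of step $\tau\ge2$ we also improve the exponent $1/\tau$ of exponential coordinates. As consequences, the Euclidean quantised calculus on $\HH^1$, optimised over all charts, has critical index $9/2$, and every rank one symmetric space of non-compact type is quasi-isometric to a strictly quarter-pinched Hadamard manifold.
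\end{abstract}

\maketitle

\section{Introduction}

In the quantised calculus of Connes \cite{Co}, the regularity of a function $b$ is read from the singular values of a commutator $[M_b,T]$, where $M_b$ is multiplication by $b$. For the Riesz transforms $R_j$ on $\RR^d$, $d\ge2$, Janson and Wolff \cite{JW} showed that
\begin{enumerate}[(a)]
\item for $p>d$, the commutators $[M_b,R_j]$ lie in the Schatten class $\cL_p$ exactly when $b$ lies in the Besov space $B_p^{d/p}$;
\item for $p\le d$, they lie in $\cL_p$ only when $b$ is constant.
\end{enumerate}
Fan, Lacey and Li \cite{FLL} treated Heisenberg groups, and Li, Xiong and Yang \cite{LXY} treated all stratified Lie groups $\GG$, including the weak endpoint. The statements keep their form, but the homogeneous dimension takes the place of $d$. Hyt\"onen \cite{Hy1,Hy2} has since extended the theory to metric spaces.

Now $\GG$ is homeomorphic to $\RR^d$, so the two calculi live on the same topological space. One may ask how much of the difference between them survives a change of coordinates. Call a homeomorphism $f:\RR^d\to\GG$ a \emph{chart}. Call it an \emph{$\alpha$-H\"older chart} if it is locally $\alpha$-H\"older from the Euclidean distance to the Carnot--Carath\'eodory distance. Such a chart turns compactly supported Lipschitz functions on $\GG$ into Euclidean symbols of class $\cL_p$ for all $p>d/\alpha$.

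Finding the best $\alpha$ is the H\"older equivalence problem of Gromov \cite[\S0.5]{Gr}. On a group of step $\tau$, exponential coordinates give $\alpha=1/\tau$. For the first Heisenberg group $\HH^1$, Gromov proved that $\alpha\le2/3$. The assertion that $1/2$ cannot be improved on Heisenberg groups is known as Gromov's conjecture. It has been confirmed under additional hypotheses on the map \cite{BHW,LZ,HMS}; see also \cite{Zu}. The closest earlier work is that of Wenger and Young \cite{WY}. For every $\alpha<2/3$ they constructed proper, locally $\alpha$-H\"older maps $\RR^3\to\HH^1$ of degree one. Their maps are not injective, and to our knowledge the range $1/2<\alpha\le2/3$ has remained open for homeomorphisms.

A companion question concerns the negatively curved group $\GG\rtimes\RR$, where $\RR$ acts by dilations. Can its curvature pinching be made better than $\tau^2$ within its quasi-isometry class? For complex, quaternionic and octonionic hyperbolic spaces, this asks whether quarter-pinching is optimal. Pansu studied this question in \cite{P1}, where he obtained sharp bounds for other homogeneous spaces, and he related it to the H\"older problem in \cite{P2}. No improvement is possible for metrics invariant under a lattice of $\GG$ \cite{BK}, or on compact complex hyperbolic manifolds \cite{He,YZ}.

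We will prove that
\begin{enumerate}[(a)]
\item the exponent $1/\tau$ is never optimal when $\tau\ge2$;
\item the pinching $\tau^2$ is never optimal when $\tau\ge2$;
\item $\HH^1$ has an $\alpha$-H\"older chart exactly when $\alpha<2/3$.
\end{enumerate}

The main obstacle is to keep injectivity through infinitely many modifications of a map. We avoid it by constructing a single smooth expanding map at bounded distance from a dilation. The argument of Shub \cite{Sh} conjugates the two, and the conjugacy is the chart. The problem is thereby reduced to finding one diffeomorphism which makes the lines of the top layer almost tangent to the lower layers. Near one line this is done by a spiral, as in Nash's construction \cite{Na}. We then make every line spend most of its time in such spirals. To reach $2/3$ we collapse, by a contact map, the whole region where the lines are not horizontal. This step uses gradient-like contact flows and convex surfaces, ideas due to Eliashberg--Gromov \cite{EG} and Giroux \cite{Gi}. What we need of them is proved below by explicit formulas.

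\subsection{Stratified Lie groups}

\subsubsection{Basic structures}
Let $\GG$ be a simply connected Lie group with Lie algebra
\[
\g=\g_1\oplus\dots\oplus\g_\tau,\qquad [\g_1,\g_i]=\g_{i+1},\qquad \g_\tau\neq0,\qquad \g_{\tau+1}=0 .
\]
We assume $\tau\ge2$ and put $d=\dim\g$, $k=\dim\g_\tau$. The dilation $\delta_r$ is the automorphism acting by $r^i$ on $\g_i$. The top layer is central, and has a basis of the form
\[
Z_i=[U_i,V_i],\qquad U_i\in\g_1,\quad V_i\in\g_{\tau-1},\quad 1\le i\le k .
\]
Fix an inner product for which the layers are orthogonal and this basis is orthonormal. It defines a left-invariant Riemannian metric $g$, with distance $d_R$, and a Carnot--Carath\'eodory distance $d_c$. Both distances are proper and induce the usual topology. We have $d_R\le d_c$ and $d_c(\delta_rp,\delta_rq)=r\,d_c(p,q)$. In exponential coordinates $d_R$ is locally comparable to the Euclidean distance. Balls $B(x,r)$ in $\GG$ refer to $d_c$.

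\subsubsection{Bounded diffeomorphisms}
We regard elements of $\g$ as left-invariant vector fields. For a smooth map $F:\GG\to\GG$, let $DF(p):\g\to\g$ be its differential in this frame, with blocks $D_{ij}F(p):\g_j\to\g_i$. The norm $\|\cdot\|$ of a matrix function includes the supremum over its domain. If $F(p)=p\,\gamma(p)$, then
\begin{equation}\label{right}
DF(p)=\Ad(\gamma(p))^{-1}+D\gamma(p).
\end{equation}
For $F^{(r)}=\delta_r\circ F\circ\delta_{1/r}$ we have
\begin{equation}\label{scale}
D_{ij}F^{(r)}=r^{\,i-j}\,(D_{ij}F)\circ\delta_{1/r}.
\end{equation}

Let $C_b^\infty$ denote the functions which are bounded together with all their left-invariant derivatives. We call a diffeomorphism $F$ \emph{bounded} if
\[
\sup_p d_c(p,F(p))<\infty,\qquad DF\in C_b^\infty,\qquad \|D(F^{-1})\|<\infty .
\]
Bounded diffeomorphisms form a group, which is stable under $F\mapsto F^{(r)}$. A diffeomorphism commuting with the left action of a cocompact lattice is bounded.

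\subsection{Schatten class}
A compact operator belongs to $\cL_p$ if its singular values are $p$-summable. For $u\in C_c(\RR^d)$ and $d<p<\infty$, the theorem of \cite{JW} reads
\begin{equation}\label{JW}
[M_u,R_j]\in\cL_p\ \text{ for all }j\quad\Longleftrightarrow\quad \iint\frac{|u(x)-u(y)|^p}{|x-y|^{2d}}\,dx\,dy<\infty .
\end{equation}
Call a chart $f$ \emph{$p$-summable} if $[M_{b\circ f},R_j]\in\cL_p$ for all $j$ and all compactly supported $d_c$-Lipschitz functions $b$. Let $p(\GG)$ be the infimum of those $p$ for which a $p$-summable chart exists. Exponential coordinates give $p(\GG)\le d\tau$.

\subsection{Main results}

\begin{theorem}\label{general}
Let $\GG$ be a stratified Lie group of step $\tau\ge2$.
\begin{enumerate}[\rm(a)]
\item $\GG$ has an $\alpha$-H\"older chart for some $\alpha>1/\tau$.
\item The group $\GG\rtimes\RR$, with any left-invariant Riemannian metric, is quasi-isometric to a complete simply connected Riemannian manifold whose sectional curvatures lie in $[-\kappa^2,-1]$ for some $\kappa<\tau$.
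\end{enumerate}
\end{theorem}

Part (a) disproves Gromov's conjecture on every Heisenberg group. On the first one the answer is complete.

\begin{theorem}\label{sharp}
Let $\alpha>0$. The Heisenberg group $\HH^1$ has an $\alpha$-H\"older chart if and only if $\alpha<2/3$. For $\alpha\ge2/3$ there is no injective $\alpha$-H\"older map from a non-empty open subset of $\RR^3$ into $\HH^1$.
\end{theorem}

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}[\rm(a)]
\item We have $p(\GG)<d\tau$ for every non-abelian $\GG$, and $p(\HH^1)=9/2$.
\item Each complex, quaternionic or octonionic hyperbolic space is quasi-isometric to a Hadamard manifold with sectional curvatures in $[-\kappa^2,-1]$ for some $\kappa<2$.
\end{enumerate}
\end{corollary}

The value $9/2$ lies strictly between the intrinsic critical index $4$ of \cite{FLL,LXY} and the bound $6$ from exponential coordinates. We do not determine the best exponent for other groups, nor the best pinching.

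Parts (a) and (b) of Theorem \ref{general} are proved in Sections \ref{s2} and \ref{s3}. Theorem \ref{sharp} is proved in Section \ref{s4}, which uses only Lemma \ref{shub} from the preceding two sections. Section \ref{s5} contains the proof of Corollary \ref{cor}. The symbols $\lesssim$ and $\simeq$ suppress constants that are independent of the parameters being varied.

\section{Proof of Theorem \ref{general} (a)}\label{s2}

\subsection{Charts from expanding maps}

\begin{lemma}\label{shub}
Let $F$ be a bounded diffeomorphism, $\lambda\ge2$ and $\Lambda=\delta_\lambda\circ F$. Suppose that $1<\mu_-\le\mu_+$ and
\begin{equation}\label{expand}
\mu_-|\xi|\le|D\Lambda(p)\xi|\le\mu_+|\xi|\qquad(p\in\GG,\ \xi\in\g).
\end{equation}
Then $\GG$ has an $\alpha$-H\"older chart with $\alpha=\log\lambda/\log\mu_+$.
\end{lemma}

\begin{proof}
Put $f_j=\delta_{\lambda^{-j}}\circ\Lambda^j$ and $D_0=\sup_p d_c(p,F(p))$. Then
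\[
d_c(f_{j+1}(p),f_j(p))=\lambda^{-j}d_c(F(\Lambda^jp),\Lambda^jp)\le D_0\lambda^{-j}.
\]
Hence $f_j$ converges uniformly to a continuous map $f$ with $d_c(f,f_j)\le2D_0\lambda^{-j}$. Consequently
\begin{equation}\label{shadow}
\big|\lambda^jd_c(f(p),f(q))-d_c(\Lambda^jp,\Lambda^jq)\big|\le4D_0\qquad(j\ge0).
\end{equation}
The diffeomorphism $\Lambda^{-1}$ is $\mu_-^{-1}$-Lipschitz for $d_R$. So $f(p)=f(q)$ implies $\mu_-^jd_R(p,q)\le4D_0$ for all $j$, that is, $p=q$. Thus $f$ is injective, and it is open by invariance of domain. It is proper, being at bounded distance from the identity. Hence it is a homeomorphism of $\GG$.

If $\mu_+^{-j-1}<d_R(p,q)\le\mu_+^{-j}$ with $j\ge0$, then $d_R(\Lambda^jp,\Lambda^jq)\le1$, and so $d_c(\Lambda^jp,\Lambda^jq)\lesssim1$. By \eqref{shadow}, $d_c(f(p),f(q))\lesssim\lambda^{-j}\lesssim d_R(p,q)^\alpha$. The required chart is $f\circ\exp$.
\end{proof}

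\subsection{Contracting one central direction}
Fix $i$, and write $Z=Z_i$, $U=U_i$, $V=V_i$. In exponential coordinates adapted to the layers, write $p=(w,z)$ with $w\in\RR^{d-k}$ and $z\in\g_\tau$. Then $w$ is the image of $p$ in $\BB=\GG/\exp\g_\tau$. Let $\zeta(p)$ be the $Z$-coordinate of $z$, and let $I=(-\frac12,\frac12)^{d-k}$.

In this subsection, \emph{equivariant} means commuting with translation by $\exp Z$ and by $\exp(tZ_j)$ for all $t\in\RR$ and $j\ne i$.

\begin{lemma}\label{column}
There are $\eta_0\in(0,\frac14)$ and an equivariant diffeomorphism $\Psi$ of $\GG$ such that $\Psi(p)=p$ when $w$ lies outside a compact subset of $I$, and
\[
D_{\tau\tau}\Psi(p)Z=0\qquad\text{when }|w|_\infty\le\eta_0 .
\]
\end{lemma}

\begin{proof}
For a large integer $l$, let
\[
\gamma(t)=(\pi l)^{-1/2}\big(\cos(2\pi lt)\,U+\sin(2\pi lt)\,V\big).
\]
This curve lies in $I$ and satisfies $[\gamma,\gamma']=2Z$. For $0\le s\le1$ consider the equivariant map $\Psi_s(p)=p\exp(s\gamma(\zeta(p)))$. Since $Z$ is central, \eqref{right} gives
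\begin{align*}
D\Psi_s\,\xi&=\Ad(\exp s\gamma)^{-1}\xi+(\xi\zeta)(s\gamma'-s^2Z)\\
&=\Ad(\exp s\gamma)^{-1}\big(\xi+(\xi\zeta)(s\gamma'+s^2Z)\big).
\end{align*}
As $Z\zeta=1$, we get $D\Psi_1Z=\gamma'$, which has no component in $\g_\tau$.

On $\{w=0\}$ we have $\xi\zeta=\langle\xi,Z\rangle$, so there $\det D\Psi_s=1+s^2$. Moreover, $\Psi_s(0,z)=(s\gamma(\zeta),z)$ is injective in $z$. Pass to the quotient by the central lattice spanned by $Z_1,\dots,Z_k$, in which $\{w=0\}$ is compact. For small $\eta_0$, the maps $\Psi_s$ form an isotopy of embeddings of $\{|w|_\infty<2\eta_0\}$ into $\{w\in I\}$, starting at the inclusion.

Multiply its velocity field by $\chi(w\circ\Psi_s^{-1})$, where $\chi$ is smooth, compactly supported in $\{|w|_\infty<2\eta_0\}$, and equal to $1$ for $|w|_\infty\le\eta_0$. The time-one map of the resulting equivariant field, lifted to $\GG$, is the required $\Psi$.
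\end{proof}

\begin{lemma}\label{onedir}
There is a constant $C_1\ge1$ such that for every $\eps>0$ some bounded diffeomorphism $F$ satisfies
\[
DF\,Z_j=Z_j\quad(j\ne i),\qquad |D_{\tau\tau}F\,Z|\le4\eps,\qquad \|D_{11}(F^{-1})\|\le C_1 .
\]
\end{lemma}

\begin{proof}
Constants denoted by $C$ do not depend on $\eps$ or on the choices made below.

\emph{Step 1: filling almost all of the space with spirals.}
Let $q$ be a large even integer and $\eta>0$ small. The set $I'=\{|w|_q\le\frac12-\eta\}$ lies in $I$, and $|I\setminus I'|$ can be made as small as we wish. Choose a diffeomorphism $\psi$ of $[0,\infty)$ which is linear near $0$, equals the identity on a neighbourhood of $[\frac12,\infty)$, and satisfies
\[
\psi(\eta_0)=\tfrac12-\eta,\qquad 0<\psi'\le1/\eta_0 .
\]
Define $S$ by $S^{-1}(w,z)=(\psi(|w|_q)w/|w|_q,z)$. Then $S$ maps $\{w\in I'\}$ into $\{|w|_\infty\le\eta_0\}$, and $DS\,Z=Z$. Also $\|D(S^{-1})\|\le C$, because the left-invariant and coordinate frames are uniformly comparable on $\{w\in I\}$.

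The group $\BB$ is tiled by left translates of the half-open unit cube. This follows by induction on the step: lift a tiling of the quotient by the top layer, and stack each lifted cube by integer translations in that layer. So there are disjoint sets $b_\nu I$ covering $\BB$ up to a null set. By comparing volumes, the left translates of a fixed compact set meet boundedly many of them.

Choose lifts $g_\nu\in\GG$ of $b_\nu$. Put $F_1(p)=g_\nu\,(\Psi\circ S)(g_\nu^{-1}p)$ when $w\in b_\nu I$, and $F_1(p)=p$ elsewhere. This is an equivariant bounded diffeomorphism with $\|D(F_1^{-1})\|\le C$. The function
\[
\varphi(w,z)=\sup_{z'}|D_{\tau\tau}F_1(w,z')Z|
\]
depends only on $w$, is $d_R$-Lipschitz, is at most $C$, and vanishes over $\bigcup_\nu b_\nu I'$.

Define $\Theta:\TT^{d-k}\to\GG$, with $\TT=\RR/\ZZ$, by $\Theta(\vartheta)=((\sin2\pi\vartheta_j)_j,0)$. The image of Haar measure in $\BB$ is absolutely continuous and compactly supported. We may therefore fix $q$ and $\eta$ so that
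\begin{equation}\label{spaceav}
\int_{\TT^{d-k}}\varphi(p\,\Theta(\vartheta))\,d\vartheta\le\eps\qquad\text{for all }p\in\GG .
\end{equation}

\emph{Step 2: making every line sample this average.}
Take $\chi\in C_c^\infty(\BB)$ with $0\le\chi\le1$ and $\chi=1$ on $\overline I$. Each set $b_\nu\operatorname{supp}\chi$ meets boundedly many others. So for some $J$ we can choose $n_\nu\in\{1,\dots,J\}$ which differ whenever two of these sets meet. Put
\[
a(p)=\sum_\nu\chi(b_\nu^{-1}w)\cos\big(2\pi n_\nu\zeta(g_\nu^{-1}p)\big).
\]
Then $a\in C_b^\infty$, and $Z_ja=0$ for $j\neq i$. Each function $t\mapsto a(p\exp tZ)$ belongs to the compact family
\[
\mathcal P=\Big\{\sum_{n=1}^Jc_n\cos(2\pi nt+\phi_n):\ c_n\ge0,\ \max_nc_n=1\Big\}
\]
of non-constant trigonometric polynomials. By van der Corput's lemma, $\int_0^1e^{iAP(t)}dt\to0$ as $|A|\to\infty$, uniformly for $P\in\mathcal P$.

Fix $\omega\in\RR^{d-k}$ with rationally independent coordinates. By Weyl's criterion, the distribution of $AP(t)\omega$ in $\TT^{d-k}$ tends to Haar measure as $A\to\infty$, uniformly in $P$. The integrands in \eqref{spaceav} are uniformly bounded and uniformly Lipschitz. Hence we may fix $A$ so that
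\begin{equation}\label{timeav}
\int_0^1\varphi\big(p\,\Theta(AP(t)\omega)\big)\,dt\le2\eps\qquad(p\in\GG,\ P\in\mathcal P).
\end{equation}

For a large integer $m$, let
\[
F_0(p)=p\,\Theta\big(A\,a(\delta_{1/m}p)\,\omega\big).
\]
By \eqref{right}, $DF_0=\Ad(\Theta)^{-1}+O(1/m)$. Thus $F_0$ is a local diffeomorphism at bounded distance from the identity. It is proper, hence a covering, hence a diffeomorphism. It is bounded, with $\|D(F_0^{-1})\|\le C$ and $DF_0Z=Z+O(1/m)$.

Put $F_2=F_1\circ F_0$, $v=D_{\tau\tau}F_2\,Z$ and $M=m^\tau$. The map $F_2$ commutes with $\exp(MZ)$ and with $\exp(tZ_j)$ for $j\ne i$. Also $|v|\le\varphi\circ F_0+O(1/m)$. By \eqref{timeav}, for large $m$,
\begin{equation}\label{lineav}
\frac1M\int_0^M|v(p\exp tZ)|\,dt\le3\eps\qquad\text{for all }p\in\GG .
\end{equation}

\emph{Step 3: reparametrising the lines.}
Let $\varrho=(|v|^2+\eps^2)^{1/2}$, and let $\bar\varrho(p)$ be the mean of $\varrho(p\exp tZ)$ over $0\le t\le M$. Then $\eps\le\bar\varrho\le4\eps$ by \eqref{lineav}. Define
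\[
c(p)=\frac1M\int_0^Mt\,\Big(\frac{\varrho}{\bar\varrho}-1\Big)(p\exp tZ)\,dt,\qquad R(p)=p\exp(c(p)Z).
\]
Integration by parts gives $1+Zc=\varrho/\bar\varrho$. Moreover $c\in C_b^\infty$, $Z_jc=0$ for $j\ne i$, and $DR\,\xi=\xi+(\xi c)Z$. So $R$ is a bounded diffeomorphism.

The map $F=F_2\circ R^{-1}$ satisfies $DF\,Z_j=Z_j$ for $j\ne i$, and
\[
|D_{\tau\tau}F(R(p))Z|=\frac{\bar\varrho(p)}{\varrho(p)}\,|v(p)|\le4\eps .
\]
Finally, $DR$ changes only the top component of a vector. Therefore $D_{11}(F^{-1})=D_{11}(F_2^{-1})$, and this has norm at most $C$.
\end{proof}

\subsection{Contracting the top layer}

\begin{proposition}\label{key}
There are a bounded diffeomorphism $F$ and $\lambda\ge2$ such that $\Lambda=\delta_\lambda\circ F$ satisfies \eqref{expand} with
\[
1<\mu_-<\lambda\qquad\text{and}\qquad\mu_+<\mu_-^{\tau}.
\]
\end{proposition}

\begin{proof}
Let $F$ and $\tilde F$ be bounded diffeomorphisms. By \eqref{scale} and the chain rule, as $r\to0$,
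\begin{align*}
D_{\tau\tau}(\tilde F^{(r)}\circ F)&=D_{\tau\tau}\tilde F^{(r)}\,D_{\tau\tau}F+O(r),\\
D_{11}\big((\tilde F^{(r)}\circ F)^{-1}\big)&=D_{11}(F^{-1})\,D_{11}\big((\tilde F^{(r)})^{-1}\big)+O(r),
\end{align*}
with the factors evaluated at the appropriate points. Rescaling does not change the values taken by a diagonal block.

Apply Lemma \ref{onedir} for $i=1,\dots,k$ and compose the resulting maps, each rescaled by a sufficiently small factor chosen after the previous ones. The $i$-th top block is within $4\eps$ of the orthogonal projection onto $Z_i^\perp$, and the product of these $k$ projections is zero. So there is $C_0\ge1$ such that for every $\eps>0$ some bounded diffeomorphism $F$ satisfies
\[
\|D_{\tau\tau}F\|\le\eps,\qquad\|D_{11}(F^{-1})\|\le C_0 .
\]

Fix $\eps$ with $3\eps(3C_0)^\tau<1$, and replace $F$ by $F^{(r)}$ with $r$ small. By \eqref{scale}, the last block row of $DF$ now has norm at most $2\eps$, and the first block column of $D(F^{-1})$ has norm at most $2C_0$. As $\lambda\to\infty$,
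\[
\|D\Lambda\|\le2\eps\lambda^\tau+O(\lambda^{\tau-1}),\qquad
\|D(\Lambda^{-1})\|\le2C_0\lambda^{-1}+O(\lambda^{-2}).
\]
For large $\lambda$ we can take $\mu_+=3\eps\lambda^\tau$ and $\mu_-=\lambda/(3C_0)$.
\end{proof}

Since $\mu_+<\lambda^\tau$, Lemma \ref{shub} and Proposition \ref{key} prove Theorem \ref{general} (a).

\section{Proof of Theorem \ref{general} (b)}\label{s3}

Take $\Lambda$ from Proposition \ref{key}. Put $a=\log\mu_-$, $b=\log\mu_+$ and $c=(a+b)/2$, so that $0<a\le b<\tau a$. For a large integer $n$, define a field $B\in C_b^\infty$ of symmetric matrices by
\[
(\Lambda^n)^*g=g\big(e^{2n(c+B)}\,\cdot\,,\cdot\big).
\]
By \eqref{expand}, $\|B\|\le(b-a)/2$. Let $\psi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$, with $0\le\psi'\le1+\eps$. Define metrics $g_t$ on $\GG$ by
\[
g_t=g\big(e^{2ct+2n\psi(t/n)B}\,\cdot\,,\cdot\big)\quad(0\le t\le n),\qquad g_{t+n}=(\Lambda^n)^*g_t\quad(t\in\RR).
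\]
On both sides of $t=n$ we have $g_t=e^{2c(t-n)}(\Lambda^n)^*g$, so the family is smooth.

For large $K$, let $\mathcal M$ be $\GG\times\RR$ with the metric $dt^2+K^2g_t$. The slabs $\{jn\le t\le(j+1)n\}$ are mutually isometric, and bi-Lipschitz to $(\GG,g)\times[0,n]$. Hence $\mathcal M$ is complete, and it is simply connected.

\emph{Curvature.} On $0\le t\le n$ the level sets of $t$ have shape operator
\[
\mathcal S=c+\psi'(t/n)B,\qquad\text{with}\qquad\partial_t\mathcal S=n^{-1}\psi''(t/n)B .
\]
Since $B\in C_b^\infty$, their intrinsic curvature is $O(K^{-2})$. The tangential covariant derivatives of $\mathcal S$ are $O(K^{-1})$. Both bounds are uniform on the slab for fixed $n$.

By the Gauss, Codazzi and Riccati equations, the curvature operator of $\mathcal M$ differs by $O(K^{-1})$ from the direct sum of
\[
-(\mathcal S^2+\partial_t\mathcal S)\ \text{ on }\ \partial_t\wedge T\GG
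\qquad\text{and}\qquad
-\mathcal S\wedge\mathcal S\ \text{ on }\ T\GG\wedge T\GG .
\]
The eigenvalues of $\mathcal S$ lie in $[a-\eps b,b+\eps b]$. Choose first $\eps$ small, then $n$ large, then $K$ large. All sectional curvatures then lie in any prescribed neighbourhood of $[-b^2,-a^2]$. As $b/a<\tau$, a constant rescaling gives the asserted pinching.

\emph{Quasi-isometry.} The manifold $\mathcal M$ is built from copies of $\GG\times[0,n]$ by gluing $(p,n)$ in one copy to $(\Lambda^np,0)$ in the next. The group $\GG\rtimes\RR$, with the left-invariant metric $dt^2+\delta_{\lambda^t}^*g$, is built in the same way with $\delta_{\lambda^n}$ in place of $\Lambda^n$. The two gluing maps are bi-Lipschitz for $d_R$, and they are at bounded distance from each other.

Identify corresponding half-open slabs. The resulting bijection and its inverse both send pairs at distance at most $1$ to pairs at bounded distance. Since both spaces are length spaces, this is a quasi-isometry. Any two left-invariant Riemannian metrics are bi-Lipschitz equivalent, so the proof is complete. \qed

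\section{Proof of Theorem \ref{sharp}}\label{s4}

Write $\HH^1=\RR^3$ with the law $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$, and put
\[
X=\partial_x,\qquad Y=\partial_y+x\partial_z,\qquad Z=[X,Y]=\partial_z,\qquad\theta=dz-x\,dy .
\]
These descend to the compact quotient $N=\ZZ^3\backslash\HH^1$, in which $(x,y,z)$ is identified with $(x+1,y,z+y)$, $(x,y+1,z)$ and $(x,y,z+1)$. The map $(x,y)$ makes $N$ a circle bundle over $\TT^2$. A diffeomorphism of $N$ isotopic to the identity has a lift commuting with $\ZZ^3$, and this lift is bounded.

Fix $0<\eps<1/10$. In the next two subsections constants may depend on $\eps$, but not on the times $t$ and $T$.

\subsection{A contact flow}
Choose a smooth $\psi:[0,1]\to[0,1]$ with $\psi(0)=0$ and $\psi(1)=1$, whose derivatives all vanish at $0$ and $1$, and with $0<\psi'\le1+\eps$ on $(0,1)$. For $0\le x\le1$ put
\[
e_0=e^{2\pi iz},\qquad e_1=e^{2\pi i(z-y)},\qquad s=(1-\psi(x))\,e_0+\psi(x)\,e_1 .
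\]
This defines a smooth function on $N$ with $Zs=2\pi is$. We have $|s|\le1$, with equality exactly over the grid $\mathcal K=\{x=0\}\cup\{y=0\}\subset\TT^2$. Set
\[
h=\operatorname{Re}s,\qquad H=\frac{\operatorname{Im}s}{2\pi},\qquad K_\pm=\{h=\pm1\},\qquad W=(YH)X-(XH)Y+HZ .
\]
Let $W^t$ be the flow of $W$. Cartan's formula shows that the Lie derivative of $\theta$ along $W$ is $(ZH)\theta=h\theta$. Hence
\begin{equation}\label{conformal}
(W^t)^*\theta=\gamma_t\,\theta,\qquad\gamma_t=\exp\int_0^th\circ W^{t'}\,dt' .
\end{equation}

\begin{lemma}\label{flow}
We have $Wh<0$ outside $K_+\cup K_-$. On each compact subset of $N\setminus K_+$, for $t\ge0$,
\[
\|DW^t\|\lesssim e^{2\eps t},\qquad\|(DW^t)^{-1}\|\lesssim e^{(1+2\eps)t},\qquad\gamma_t\lesssim e^{-(1-\eps)t}.
\]
\end{lemma}

\begin{proof}
Put $p_0=x(1-\psi)$ and $p_1=(1-x)\psi$. Then
\[
Xs=\psi'(e_1-e_0),\qquad Ys=2\pi i(p_0e_0-p_1e_1),
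\]
and therefore
\begin{align*}
Wh&=H\,Zh+\frac1{2\pi}\operatorname{Im}\big(\overline{Xs}\,Ys\big)\\
&=-4\pi^2H^2-\psi'\,(p_0+p_1)(1-\cos2\pi y).
\end{align*}
This vanishes exactly when $s$ is real and $(x,y)\in\mathcal K$, that is, on $K_+\cup K_-$. So, after a bounded time, the orbits from a compact subset of $N\setminus K_+$ stay in any prescribed neighbourhood of $K_-$. With \eqref{conformal}, this proves the third estimate.

In the frame $(X,Y,Z)$, a vector transported by the flow satisfies $\dot v=Av$, where
\[
A=\begin{pmatrix}XYH&YYH&ZYH\\-XXH&-YXH&-ZXH\\0&0&h\end{pmatrix}.
\]
On $K_-$, either $e_0=e_1=-1$, or all derivatives of $\psi$ vanish. Since
\[
XXs=\psi''(e_1-e_0),\qquad YXs=2\pi i\,\psi'\big((x-1)e_1-xe_0\big),
\]
we find that $XXH=0$, $YXH=\psi'$ and $XYH=YXH+ZH=\psi'-1$ on $K_-$.

Thus $A$ is upper triangular on $K_-$, and its diagonal entries $\psi'-1$, $-\psi'$, $-1$ lie in $[-1-\eps,\eps]$. Use the norm $|v|_*^2=v_1^2+M^2v_2^2+M^4v_3^2$, with $M$ large, in which the entries above the diagonal become small. Then
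\[
-1-2\eps\le\frac{d}{dt}\log|v|_*\le2\eps
\]
on a neighbourhood of $K_-$. The first two estimates follow.
\end{proof}

The flow expands exponentially near $K_+$. The next lemma removes that expansion at a polynomial cost.

\begin{lemma}\label{collapse}
Let $\mathcal U$ be an open neighbourhood of $K_+$. For $T\ge0$ there are diffeomorphisms $\phi_T$ of $N$, isotopic to the identity, such that $\phi_T^*\theta=\rho_T\theta$ for a function $\rho_T>0$, and
\[
\|D\phi_T\|\lesssim e^{3\eps T},\qquad\|D(\phi_T^{-1})\|\lesssim e^{(1+3\eps)T},\qquad\sup_{N\setminus\mathcal U}\rho_T\lesssim e^{-(1-\eps)T}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma=\{h=1-\eta\}$, with $\eta>0$ small. The sets $K_\pm$ are invariant under the flow. Indeed, on them $H=XH=0$, and $YH=0$ where $x=0$; so $W$ vanishes on their circles over $\{x=0\}$ and is tangent to their circles over $\{y=0\}$. By Lemma \ref{flow}, the map $(p,t)\mapsto W^t(p)$ identifies $\Sigma\times\RR$ with $N\setminus(K_+\cup K_-)$. Take $\eta$ so small that $\Sigma\times(-\infty,1]\subset\mathcal U$.

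In these coordinates $\theta$ is a positive multiple of the $t$-invariant form $\theta_0=\beta+u\,dt$, where $\beta=\theta|_{T\Sigma}$ and $u=H|_\Sigma$. The contact condition says that $\Omega=u\,d\beta+\beta\wedge du$ is an area form on $\Sigma$. Define vector fields on $\Sigma$ by $\iota_{L_0}\Omega=\beta$ and $L=uL_0$. Then $\beta(L_0)=0$, and expanding $\iota_{L_0}\Omega=\beta$ gives
\[
\iota_L\,d\beta=(1+L_0u)\,\beta,\qquad\text{while}\qquad Lu=(L_0u)\,u .
\]
So the flow $L^\sigma$ of $L$ satisfies
\[
(L^\sigma)^*u=m_\sigma u,\qquad(L^\sigma)^*\beta=e^\sigma m_\sigma\beta,\qquad m_\sigma=\exp\int_0^\sigma(L_0u)\circ L^{\sigma'}d\sigma' .
\]

Let $\chi$ be smooth and non-decreasing, with $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$. Put
\[
\sigma(t)=\log(1+T\chi'(t)),\qquad\phi_T(p,t)=\big(L^{\sigma(t)}(p),\ t+T\chi(t)\big).
\]
Since $\beta(L)=0$, we obtain $\phi_T^*\theta_0=e^\sigma m_\sigma\theta_0$. The map $\phi_T$ is the identity for $t\le0$ and equals $W^T$ for $t\ge1$. It therefore extends to a diffeomorphism of $N$ which multiplies $\theta$ by a positive function. Letting $T$ decrease to $0$ gives an isotopy to the identity.

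The bound for $\rho_T$, and the derivative bounds where $\phi_T=W^T$, follow from Lemma \ref{flow} on $\{h\le1-\eta\}$. It remains to consider $0\le t\le1$. There
\[
0\le\sigma\le\log(1+CT),\qquad|\sigma'|\le CT,\qquad\|dL^{\pm\sigma}\|\le e^{C\sigma}.
\]
So, in the product metric of $\Sigma\times\RR$, the differential of $\phi_T$ and its inverse are bounded by $C(1+T)^C$.

The differential of $(p,t)\mapsto W^t(p)$ is $DW^t(p)$ composed with an isomorphism independent of $t$. Applying Lemma \ref{flow} for $0\le t\le T+1$, we get the bounds $C(1+T)^Ce^{2\eps T}$ and $C(1+T)^Ce^{(1+2\eps)T}$ on $N$. These imply the assertion.
\end{proof}

\subsection{Proof of sufficiency in Theorem \ref{sharp}}
Near $K_+$, where nothing is collapsed, we make the vertical lines exactly horizontal.

\begin{lemma}\label{straight}
There are a diffeomorphism $\Psi$ of $N$, isotopic to the identity, and an open neighbourhood $\mathcal U$ of $K_+$, such that $\theta(D\Psi(p)Z)=0$ whenever $\Psi(p)\in\mathcal U$.
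\end{lemma}

\begin{proof}
Let $V=X+Y$. On $\{s\ne0\}$ the circle-valued function $\zeta=(\arg s)/2\pi$ satisfies $Z\zeta=1$, so $V\zeta$ depends only on $(x,y)$. Choose $c_0\in C^\infty(N)$ which agrees, on an open neighbourhood $\mathcal O$ of $K_+$, with the real branch of $\zeta$ vanishing on $K_+$. Fix $\sigma>0$ so small that $c=\sigma c_0$ satisfies $Vc<1$.

We claim that there are functions $u\in C^\infty(\TT^2)$, of arbitrarily small supremum norm, with
\begin{equation}\label{transport}
Vu=q:=\sigma^{-1}-V\zeta\qquad\text{near }\mathcal K .
\end{equation}
On $\TT^2$ the orbits of $V$ are the diagonal circles, and these cross $\mathcal K$ transversally. Let $0\le\chi\le1$ be smooth, equal to $1$ near $\mathcal K$, and supported in its $\eta$-neighbourhood. Write $\langle\cdot\rangle$ for the mean over diagonal circles. The function
\[
\chi q-(1-\chi)\frac{\langle\chi q\rangle}{\langle1-\chi\rangle}
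\]
has mean zero and $L^1$ norm $O(\eta)$ on every such circle. Its mean-zero primitive $u$ along these circles is smooth, is $O(\eta)$, and satisfies \eqref{transport}. This proves the claim.

Put
\[
\Phi_1(p)=p\exp(u(p)Z),\qquad\Phi_2(p)=p\exp(-c(p)V).
\]
Since $Zu=0$ and $Vc<1$, these are diffeomorphisms, and scaling $u$ and $c$ to zero gives isotopies to the identity. Take $u$ so small that $\Phi_1(K_+)\subset\mathcal O$. By \eqref{right}, $D\Phi_1V=V+(Vu)Z$. As $V$ and $Z$ commute, on a neighbourhood $\mathcal U$ of $K_+$ we have
\[
D(\Phi_2\circ\Phi_1)V=V+(Vu)Z-\sigma(V\zeta+Vu)V=(Vu)Z .
\]
Let $\Psi=(\Phi_2\circ\Phi_1)^{-1}$. Then $D\Psi(p)Z$ is a multiple of $V$ whenever $\Psi(p)\in\mathcal U$.
\end{proof}

\begin{proof}[Proof of sufficiency]
Take $\Psi$ and $\mathcal U$ from Lemma \ref{straight}, and then $\phi_T$ from Lemma \ref{collapse}. Let $F$ be a bounded lift of $\phi_T\circ\Psi$ to $\HH^1$. We have
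\[
\theta(DF\,Z)=(\rho_T\circ\Psi)\,\theta(D\Psi\,Z).
\]
Where $\Psi(p)\in\mathcal U$ the second factor vanishes, and elsewhere the first factor is small. Thus
\[
\|D_{22}F\|\lesssim e^{-(1-\eps)T},\qquad\|DF\|\lesssim e^{3\eps T},\qquad\|D(F^{-1})\|\lesssim e^{(1+3\eps)T}.
\]

Set $r=e^{-T}$, $\lambda=e^{2T}$ and $\Lambda=\delta_\lambda\circ F^{(r)}$. By \eqref{scale}, the block $D_{ij}\Lambda$ has norm $\lambda^ir^{i-j}\|D_{ij}F\|$. Entry by entry, therefore,
\[
\big(\|D_{ij}\Lambda\|\big)_{i,j}\lesssim
\begin{pmatrix}e^{(2+3\eps)T}&e^{(3+3\eps)T}\\ e^{(3+3\eps)T}&e^{(3+\eps)T}\end{pmatrix}.
\]
The block $D_{ij}(\Lambda^{-1})$ has norm $r^{i-j}\lambda^{-j}\|D_{ij}(F^{-1})\|$, and $r^{i-j}\lambda^{-j}\le e^{-2T}$ for $i,j\in\{1,2\}$. Hence \eqref{expand} holds with
\[
\mu_-=C^{-1}e^{(1-3\eps)T},\qquad\mu_+=Ce^{(3+3\eps)T}.
\]
For large $T$ we have $\mu_->1$, and Lemma \ref{shub} gives a chart with exponent
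\[
\frac{2T}{(3+3\eps)T+\log C}.
\]
Taking $\eps$ small and then $T$ large makes this exceed any given $\alpha<2/3$.
\end{proof}

\subsection{Proof of necessity in Theorem \ref{sharp}}
The case $\alpha>2/3$ is Gromov's. It also follows from the endpoint $\alpha=2/3$, which we now treat.

We use the blow-up theorem of Franchi, Serapioni and Serra Cassano \cite{FSSC}. Let $P$ be the horizontal perimeter measure of a set of finite perimeter in $\HH^1$, and put $\iota_{x,r}(y)=\delta_{1/r}(x^{-1}y)$. Then for $P$-almost every $x$ there is a vertical plane $\Pi$, that is, a connected two-dimensional subgroup containing the centre, such that
\begin{equation}\label{blowup}
r^{-3}(\iota_{x,r})_*P\ \text{ converges weakly to a Haar measure of }\Pi\ \text{ as }r\to0 .
\end{equation}
In particular $P$ is asymptotically doubling. So the Lebesgue--Radon--Nikodym differentiation theorem holds with respect to $P$; see \cite[\S3.4]{HKST}.

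\begin{proof}[Proof of necessity]
Suppose that $f$ is injective and $2/3$-H\"older on a closed Euclidean ball with boundary sphere $S$. The image $E$ of the open ball is a bounded non-empty open set, and $\partial E\subset f(S)$. Let $\nu$ be the image under $f$ of area measure on $S$. The H\"older condition gives
\begin{equation}\label{lower}
\nu(B(y,r))\gtrsim r^3\qquad(y\in f(S),\ 0<r\le1).
\end{equation}
The $r$-neighbourhood of $f(S)$ therefore has volume at most
\[
Cr^{-3}\int\nu(B(y,2r))\,dy\lesssim r .
\]
So the functions $(1-d_c(\cdot,E)/r)_+$ converge to $1_E$ in $L^1$, and their horizontal gradients are bounded in $L^1$. Thus $E$ has finite perimeter. Its perimeter measure $P$ is supported in $f(S)$, and is non-zero because $1_E$ is not constant.

Choose a point $x$ at which \eqref{blowup} holds and at which, for some finite $c\ge0$,
\[
|\nu-cP|(B(x,r))=o(r^3).
\]
Write $\iota_r=\iota_{x,r}$. Then $\nu(B(x,r))\lesssim r^3$ for small $r$, and $r^{-3}(\iota_r)_*\nu$ converges weakly to a measure supported in $\Pi$. By \eqref{lower}, every limit of points of $\iota_r(f(S))$, as $r\to0$, lies in $\Pi$. Conversely, by \eqref{blowup}, every point of $\Pi$ is such a limit.

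The group $\Pi$ is abelian, and its central exponential coordinate $z$ satisfies
\begin{equation}\label{snow}
|z(y)-z(y')|\lesssim d_c(y,y')^2\qquad(y,y'\in\Pi).
\end{equation}
Given $M$, choose $y_1,\dots,y_M\in\Pi$ within distance $1$ of the identity and with distinct $z$-coordinates. Choose $s_i^r\in S$ with $\iota_r(f(s_i^r))\to y_i$. Let $D_i^r\subset S$ be the cap with centre $s_i^r$ and radius $r^{3/2}$.

After rescaling the caps to the unit disc, the maps $\iota_r\circ f|_{D_i^r}$ are uniformly $2/3$-H\"older. Along a sequence $r\to0$ they converge uniformly to $2/3$-H\"older maps into $\Pi$. By \eqref{snow}, the $z$-coordinate of the $i$-th limit is H\"older of order $4/3$ on the disc. It is therefore constant, equal to $z(y_i)$.

The limits thus have disjoint images, so the caps are eventually disjoint. Their images under $f$ lie in $B(x,Cr)$, with $C$ independent of $M$. Hence
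\[
Mr^3\lesssim\nu(B(x,Cr))\lesssim r^3,
\]
which is impossible for large $M$.
\end{proof}

\section{Applications to Schatten classes and rank one symmetric spaces}\label{s5}

\begin{proof}[Proof of Corollary \ref{cor} {\rm(a)}]
If $f$ is an $\alpha$-H\"older chart and $b$ is Lipschitz with compact support, then $b\circ f$ is $\alpha$-H\"older with compact support. By \eqref{JW}, $f$ is $p$-summable for $p>d/\alpha$. Theorems \ref{general} and \ref{sharp} give $p(\GG)<d\tau$ and $p(\HH^1)\le9/2$.

Suppose now that $f$ is a $p$-summable chart of $\HH^1$ with $p<9/2$. We may assume $3<p<q<9/2$. Let $\Omega$ be the closed unit ball of $\RR^3$. Consider the Banach space of Lipschitz functions $b$ supported in a large fixed ball of $\HH^1$. On this space the Besov seminorm of $b\circ f$ is finite and lower semicontinuous. By Baire's theorem it is bounded by a multiple of the Lipschitz constant of $b$.

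For $r\le\diam f(\Omega)$, split a maximal $r/4$-separated subset of $f(\Omega)$ into boundedly many $4r$-separated sets $A_i$. Put $b_i=(r/2-d_c(\cdot,A_i))_+$. If two points of $f(\Omega)$ have distance in $[r,2r]$, then the values of some $b_i$ at them differ by at least $r/4$. Hence
\[
\iint_{\{x,y\in\Omega\,:\ r\le d_c(f(x),f(y))\le2r\}}\frac{dx\,dy}{|x-y|^6}\lesssim r^{-p}.
\]
Multiplying by $r^q$ and summing over dyadic $r$, we get
\begin{equation}\label{besov}
\iint_{\Omega\times\Omega}\frac{d_c(f(x),f(y))^q}{|x-y|^6}\,dx\,dy<\infty .
\end{equation}

Let $S$ be a sphere about $0$ with radius in $(\frac14,\frac12)$. For $x,y\in S$, use the triangle inequality through a point $w$, and average over the ball of radius $|x-y|/4$ about their midpoint. This gives
\[
\mathcal E(S):=\iint_{S\times S}\frac{d_c(f(x),f(y))^q}{|x-y|^5}\,dx\,dy\lesssim\int_S\int_\Omega\frac{d_c(f(x),f(w))^q}{|x-w|^6}\,dw\,dx .
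\]
By \eqref{besov}, we can choose $S$ with $\mathcal E(S)<\infty$. For a cap $D\subset S$ of radius $\ell$, the fractional Morrey inequality, applied to the functions $d_c(f(\cdot),y)$, gives $(\diam f(D))^q\lesssim\ell\,\mathcal E(D)$. Cover $S$ by $O(\ell^{-2})$ such caps $D_i$ with bounded overlap. By H\"older's inequality,
\[
\sum_i(\diam f(D_i))^3\lesssim\ell^{3/q}\,\ell^{-2(1-3/q)}=\ell^{9/q-2}\longrightarrow0 .
\]

So $f(S)$ has finite covers by open balls $B(y_i,r_i)$ with $\sum r_i^3\to0$. Let $E$ be the image of the open ball bounded by $S$. The maximum of $1_E$ and the functions $\min\{1,(2-d_c(\cdot,y_i)/r_i)_+\}$ is Lipschitz. It tends to $1_E$ in $L^1$, and its horizontal gradient has $L^1$ norm $O(\sum r_i^3)$. Thus $1_E$ is constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} {\rm(b)}]
Apart from those of constant curvature, these spaces are the groups $\GG\rtimes\RR$ with a left-invariant metric, where $\GG$ is a complex, quaternionic or octonionic Heisenberg group. Such groups have step two, so Theorem \ref{general} (b) applies.
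\end{proof}

\end{document}
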